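\documentclass[10pt,a4paper,twoside]{amsart}

\usepackage{amsfonts, amssymb, amsmath, amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\def\Ocal{\mathcal{O}}
\def\Acal{\mathcal{A}}
\def\Bcal{\mathcal{B}}
\def\Kcal{\mathcal{K}}
\def\Scal{\mathcal{S}}
\def\ZZ{\mathbb{Z}}

\title{The Brun--Titchmarsh problem through Kakeya sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\subjclass[2010]{Primary: 11N35, 11N36, Secondary: 11B25, 11N05}
\keywords{Brun--Titchmarsh inequality, Admissible sets, Arithmetic Kakeya conjecture}

\begin{abstract}
  The largest admissible subset of $[1,N]$ is believed to have
  $(1+o(1))\pi(N)$ elements, which would give the Brun--Titchmarsh
  inequality with the constant~$1$. We show that this belief implies
  Bourgain's arithmetic Kakeya conjecture, with a loss smaller than any
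  power of the logarithm. The proof turns any family of heavily
  overlapping progressions into a large sifted set. Applied to a new such
  family, it gives unconditionally admissible sets that outnumber the
  primes by $\pi(N)(\log\log N)^{-1/2-o(1)}$.
\end{abstract}

\maketitle

\section{Introduction and results}

The weighted large sieve of H.\,L.~Montgomery \& R.\,C.~Vaughan
\cite{MV} shows that an interval of length~$N$ contains at most
$2N/\log N$ primes. O.~Ramar\'e \& J.-C.~Schlage-Puchta enlarged the
denominator to $\log N+3.53$ for large~$N$ in~\cite{RSP}, and
O.~Ramar\'e studied this secondary term for general sieves
in~\cite{Ramare} by means of the Parseval identity. Such arguments use
only that the primes avoid one class modulo each small prime. Let us call
a set of integers \emph{admissible} when it misses a residue class modulo
every prime, and let $\rho^*(N)$ be the largest size of an admissible
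subset of $[1,N]$. We have $\pi(M+N)-\pi(M)\le\rho^*(N)$ when $M\ge N$,
and the prime tuples conjecture predicts equality for infinitely
many~$M$. Thus $\rho^*(N)$ is the best bound that a sieve can aim at. It
is known that
\begin{equation}
  \label{known}
  \pi(N)+(\log2+o(1))\frac{N}{(\log N)^2}\le\rho^*(N)\le(2+o(1))\pi(N),
\end{equation}
the lower bound being due to D.~Hensley \& I.~Richards~\cite{HR}.

\subsection*{A challenge}
The common belief, see for instance~\cite{Granville}, is that
\begin{equation}
  \label{conj}
  \rho^*(N)=(1+o(1))\pi(N).
\end{equation}
The classical obstruction to~\eqref{conj} is multiplicative:
A.~Granville showed in~\cite{Granville} that Siegel zeros would make the
factor~$2$ in~\eqref{known} optimal. Now that these zeros have been ruled
out in~\cite{OpenAI}, one may ask what else stands in the way. Our first
theorem exhibits obstructions of a different nature.

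\begin{thm}
  \label{Kakeya}
  Assume~\eqref{conj}, and let $\eta>0$.
  \begin{enumerate}
  \item Let $D$ be large enough. If a set of integers contains, for every
    $d\in\{1,\dots,D\}$, a progression of difference~$d$ with at least
    $D^\eta$ terms, then it has at least $D/(\log D)^\eta$ elements.
  \item When $n$ is large enough, the equation $x^3+y^3=n$ has at most
    $(\log n)^\eta$ solutions in coprime positive integers.
  \end{enumerate}
\end{thm}
\noindent
The first conclusion, with the weaker lower bound $D^{1-o(1)}$, is
J.~Bourgain's form of the arithmetic Kakeya conjecture. It implies that
Besicovitch sets have full upper Minkowski dimension in every Euclidean
space; see~\cite{Bourgain}, and Eq.\,(1.1) in the paper~\cite{GR} by
B.~Green \& I.\,Z.~Ruzsa. A sieve that reaches the constant~$1$ in the
Brun--Titchmarsh inequality would therefore prove both statements.

\subsection*{An unconditional result}
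The same mechanism brings the lower bound in~\eqref{known} close to
contradicting~\eqref{conj}.

\begin{thm}
  \label{Dense}
  There is a constant $c>0$ such that, when $N$ is large enough,
  \begin{equation*}
    \rho^*(N)\ge(1+\delta(N))\pi(N),
    \qquad
    \delta(N)=\frac{c}{(\log\log N)^{1/2}(\log\log\log N)^{3/2}}.
  \end{equation*}
\end{thm}

\begin{cor}
  \label{Narrow}
  When $m$ is large enough, there is an admissible set of $m$ integers
  of diameter at most $(1-\tfrac12\delta(m))\,m\log m$.
\end{cor}
\noindent
The lower bound in~\eqref{known} corresponds to the diameter
$m\log m+(1+o(1))m\log\log m$; see~\cite{Polymath} for the role of this
quantity in the study of gaps between primes. We neither prove nor
disprove~\eqref{conj}, and we do not lower the factor~$2$.

\subsection*{On the method}
A.~Schinzel proposed, see~\cite{HR} and~\cite{GoRo}, to remove a non-zero
class modulo the small primes, and the zero class modulo the other ones.
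This lets products $hp$ survive, where $h$ is smooth and $p$ is a large
prime, and one gains because primes are denser near $N/h$ than near~$N$.
The difficulty lies with the primes $p$ in $(N^{1-\varepsilon},N]$. Their
zero classes have to be kept, and removing random classes instead costs a
proportion~$\varepsilon$ of the set, which is more than the gain. Our
remedy is to make these classes overlap, so that their union has density
$o(1)$. This is a Kakeya problem.

The construction by quadratic residues in~\cite[Section~5]{GR}, which
K.~Chen \& S.~Korsky applied to prime differences in~\cite{CK}, handles
$\varepsilon$ of order $1/\log\log N$. We show that integer points on
quadrics give rise to overlapping progressions as well, and reach
$\varepsilon=(\log\log N)^{-1/2-o(1)}$ by using an integer with many close
divisors. This example cannot be pushed to a fixed~$\varepsilon$, on
account of Ruzsa's conjecture on divisors in short intervals, a proof of
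which has just appeared in~\cite{Arcs}.

\subsection*{A more general result}
Let $k$, $H$ and $\ell$ be positive integers and let $R>0$. A
\emph{$(k,H,R)$-bundle of dimension~$\ell$} is a non-empty set $\Gamma$
of pairs $(a,d)\in\ZZ^\ell\times\ZZ^\ell$ such that
\begin{itemize}
\item all the coordinates of $a$ and $d$ lie in $[-H,H]$;
\item distinct pairs have distinct second components~$d$;
\item for every integer $j\in[0,k]$, we have
  $\#\{a+jd:(a,d)\in\Gamma\}\le|\Gamma|/R$.
\end{itemize}
This notion gets weaker when $H$ increases or $R$ decreases. Both
theorems above follow from the next one.

\begin{thm}
  \label{Transfer}
  There are absolute constants $\varepsilon_0\in(0,1/3]$ and $N_0$ with
  the following property. Let $N\ge N_0$ be an integer. Assume that there
  is a $(k,H,R)$-bundle of dimension~$1$ with
  \begin{equation*}
    k=N^\varepsilon,\qquad
    (\log N)^{-1/2}\le\varepsilon\le\varepsilon_0,\qquad
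    H\le\sqrt N,\qquad R\ge(\log N)^3.
  \end{equation*}
  Then
  \begin{equation*}
    \rho^*(N)\ge\biggl(1+\frac{\varepsilon}{5\log(1/\varepsilon)}\biggr)\pi(N).
  \end{equation*}
\end{thm}
\noindent
The only facts on primes that we use are Mertens' estimates and the
formula $\pi(x)=(1+\Ocal(1/\log x))\,x/\log x$. All implied constants are
absolute.

\section{A covering lemma}

A bundle may have very few differences, and none of them need be prime.
However, adding the same integer to all of them preserves the overlaps.
We use random translations, as in~\cite[Proposition~2.1]{GR}, to reach
every modulus.

\begin{lem}
  \label{Cover}
  Let $\Gamma$ be a $(k,H,R)$-bundle of dimension~$1$ with $R\ge3$. Let
  $D$ and $N$ be integers such that $\max(4H,3N/k)\le D\le N$. There is a
  set $\Kcal_D\subset\ZZ$ with
  \begin{equation*}
    |\Kcal_D|\le 14N(\log R)/R
  \end{equation*}
  such that, for every integer $q\in(D,2D]$, some residue class
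  modulo~$q$ has all its elements from $[1,2N]$ inside~$\Kcal_D$.
\end{lem}

\begin{proof}
  For an integer $b$, let us set
  \begin{equation*}
    \Kcal(b)=\{a+j(b+d):(a,d)\in\Gamma,\ 0\le j\le 3N/D\}.
  \end{equation*}
  There are at most $4N/D$ values of~$j$, none of them exceeding~$k$, so
  that $|\Kcal(b)|\le4N|\Gamma|/(DR)$.

  We say that $b$ \emph{serves} $q\in(D,2D]$ when $q=b+d$ for some
  $(a,d)\in\Gamma$. In this case, an integer $a+jq$ that lies in $[1,2N]$
  has $j\ge0$, because $a\le H<q$, and $j\le(2N+H)/D\le3N/D$. Hence
  $\Kcal(b)$ contains all the elements of the class $a\bmod q$ that lie
  in $[1,2N]$.

  Let us pick $T=\lceil2D(\log R)/|\Gamma|\rceil$ integers~$b$
  independently and uniformly in $(D-H,2D+H]$. This interval contains at
  most $2D$ integers, and exactly $|\Gamma|$ of them serve a given~$q$.
  The probability that $q$ is left unserved is thus at most
  $\exp(-T|\Gamma|/(2D))\le1/R$. We fix a choice that leaves at most
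  $D/R$ moduli unserved. We let $\Kcal_D$ consist of the $T$ sets
  $\Kcal(b)$ together with the multiples in $[1,2N]$ of the unserved
  moduli. Since $|\Gamma|\le2H+1\le D$, we have
  $T\le3D(\log R)/|\Gamma|$, and therefore
  \begin{equation*}
    |\Kcal_D|\le\frac{12N\log R}{R}+\frac DR\cdot\frac{2N}{D}
    \le\frac{14N\log R}{R}.\qedhere
  \end{equation*}
\end{proof}

\section{A sum over smooth integers}

An integer is \emph{$y$-smooth} when it has no prime factor larger
than~$y$. Let us set $V(y)=\prod_{p\le y}(1-1/p)$. The next estimates
follow from Rankin's method.

\begin{lem}
  \label{Smooth}
  Let $y\ge8$ and $u\ge1$. With $h$ ranging over the $y$-smooth positive
  integers, we have
  \begin{align*}
    V(y)\sum_{h\le y^u}\frac1h&=1+\Ocal(e^{-u}),\\
    V(y)\sum_{h\le y^u}\frac{\log h}{h}&=\log y+\Ocal(1+ue^{-u}\log y).
  \end{align*}
\end{lem}

\begin{proof}
  Without the condition $h\le y^u$, the two left-hand sides are
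  respectively equal to~$1$ and to
  $\sum_{p\le y}(\log p)/(p-1)=\log y+\Ocal(1)$. To bound the tails, we
  set $\sigma=1/\log y\le1/2$. When $p\le y$, we have
  $p^\sigma-1\le2\sigma\log p$ and $p-p^\sigma\ge p/4$. Therefore
  \begin{equation*}
    V(y)\sum_h\frac{h^\sigma}{h}
    =\prod_{p\le y}\biggl(1+\frac{p^\sigma-1}{p-p^\sigma}\biggr)
    \le\exp\biggl(8\sigma\sum_{p\le y}\frac{\log p}{p}\biggr)\ll1.
  \end{equation*}
  When $h>y^u$, we have $1\le e^{-u}h^\sigma$ and
  $\sigma\log h\le ue^{-u}h^\sigma$, the latter because $te^{-t}$
  decreases for $t\ge1$. Both estimates follow.
\end{proof}

\section{Proof of Theorem~\ref{Transfer}}

We may assume that $R=(\log N)^3$. Our parameters are
\begin{equation*}
  \alpha=\frac{\varepsilon}{4\log(1/\varepsilon)},\qquad
  y=N^\alpha,\qquad z=6N/k.
\end{equation*}
Since $(\log N)^{-1/2}\le\varepsilon\le1/3$, we have $8\le y<z<N$ and
$\sqrt k\ge(\log N)^2$ as soon as $N_0$ is large enough. Notice also that
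$1/\log N\le\varepsilon^2$. We start from the set
\begin{equation*}
  \Bcal=\{hp\le N:\text{ $h$ is $y$-smooth, $h\le\sqrt k$, $p$ is prime, $p>z$}\}.
\end{equation*}

\begin{lem}
  \label{CountB}
  We have
  $\displaystyle V(y)|\Bcal|\ge(1+\alpha+\Ocal(\varepsilon^2))\frac{N}{\log N}$.
\end{lem}

\begin{proof}
  An element of $\Bcal$ determines $h$ and $p$, since $z>y$. Let us fix
  $h\le\sqrt k$. We have $N/h\ge N^{5/6}$ and
  $\pi(z)\le 6N/k\le6N/(h(\log N)^2)$. The number of available primes~$p$
  is thus at least
  \begin{equation*}
    \pi(N/h)-\pi(z)\ge\frac{N}{h\log N}
    \biggl(1+\frac{\log h}{\log N}+\Ocal\Bigl(\frac1{\log N}\Bigr)\biggr).
  \end{equation*}
  We sum over $h$ by Lemma~\ref{Smooth} with $u=2\log(1/\varepsilon)$.
  For this choice we have $y^u=\sqrt k$, $e^{-u}=\varepsilon^2$ and
  $\alpha u\le1$, and the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Transfer}]
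  As $3N/k\ge3N^{2/3}\ge4H$, Lemma~\ref{Cover} applies to every power of
  two $D$ in $[3N/k,N]$. The corresponding intervals $(D,2D]$ cover
  $(z,N]$. The union $\Kcal$ of these $\Ocal(\log N)$ sets $\Kcal_D$
  satisfies $|\Kcal|\ll N/\log N$.

  Let us pick, independently and uniformly, a class $a_p\bmod p$ for
  every $p\le y$ and an integer $\tau\in[1,N]$. We define
  \begin{equation*}
    \Acal=\{n\in\Bcal:\ n+\tau\notin\Kcal
    \text{ and $n\not\equiv a_p\bmod p$ for every $p\le y$}\}.
  \end{equation*}
  This set is admissible:
  \begin{itemize}
  \item when $p\le y$, it misses the class $a_p$;
  \item when $y<p\le z$ or $p>N$, it misses the class~$0$, since
    $\Bcal$ does;
  \item when $z<p\le N$, there is a class $c_p$ whose elements from
    $[1,2N]$ all lie in~$\Kcal$, and $\Acal$ misses the class $c_p-\tau$.
  \end{itemize}
  Each $n\in\Bcal$ belongs to $\Acal$ with probability at least
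  $V(y)(1-|\Kcal|/N)$. By Lemma~\ref{CountB}, some choice gives
  \begin{equation*}
    |\Acal|\ge V(y)|\Bcal|\bigl(1-|\Kcal|/N\bigr)
    \ge(1+\alpha+\Ocal(\varepsilon^2))\pi(N).
  \end{equation*}
  When $\varepsilon_0$ is small enough, the error term is at most
  $\alpha/5$ in absolute value. This proves the theorem.
\end{proof}

\section{Auxiliaries on bundles}

We first raise the multiplicity and lower the dimension.

\begin{lem}
  \label{Power}
  Assume that there is a $(k,H,R)$-bundle of dimension~$\ell$, and let
  $A$ be a positive integer. Then there is a
  $(k,(3H)^{A\ell},R^A)$-bundle of dimension~$1$.
\end{lem}

\begin{proof}
  The $A$-th Cartesian power of the bundle is a $(k,H,R^A)$-bundle of
  dimension~$A\ell$. We apply to both components of its pairs the linear
  form $x\mapsto\sum_{i\le A\ell}x_i(2H+1)^{i-1}$. On the integer points
  of $[-H,H]^{A\ell}$, this form is injective and bounded by
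  $(3H)^{A\ell}$. Hence the differences remain distinct. By linearity,
  the number of values of $a+jd$ does not increase.
\end{proof}

Our source of bundles is the following. A quadratic form is an affine
function along any line whose direction is isotropic. Adding such forms as
new coordinates therefore keeps these lines straight, while it separates
the directions of parallel ones.

\begin{lem}
  \label{Quadrics}
  Let $f_1,\dots,f_m$ be integer polynomials of degree~$2$ in $r$
  variables, with homogeneous quadratic parts $Q_1,\dots,Q_m$. Let
  $\mathcal{V}\subset\ZZ^r$ be a finite non-empty set of common zeros of
  these polynomials. Let $k,Z_1,\dots,Z_r$ be positive integers such that
  \begin{enumerate}
  \item $k|v_i-v'_i|\le Z_i$ for all $v,v'\in\mathcal{V}$ and all $i\le r$;
  \item for each $v\in\mathcal{V}$, the only $z\in\ZZ^r$ with $|z_i|<Z_i$
    for all $i\le r$ and $\nabla f_\mu(v)\cdot z=0$ for all $\mu\le m$ is
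    $z=0$.
  \end{enumerate}
  Let $v$ range over $\mathcal{V}$ and $z$ over the integer points of
  $\prod_i[0,Z_i)$. Then the pairs
  \begin{equation}
    \label{defad}
    a=\bigl(z,Q_1(z),\dots,Q_m(z)\bigr),\qquad
    d=\bigl(v,\nabla f_1(v)\cdot z,\dots,\nabla f_m(v)\cdot z\bigr)
  \end{equation}
  form a $(k,H,|\mathcal{V}|/3^r)$-bundle of dimension $r+m$, for any
  integer $H$ that bounds their coordinates in absolute value.
\end{lem}

\begin{proof}
  The vector $d$ determines $v$, and then $z$ by the second hypothesis.
  So we have $|\mathcal{V}|Z_1\cdots Z_r$ pairs, with distinct second
  components. Let $F_\mu(w,j)=j^2f_\mu(w/j)$ be the quadratic form
  attached to~$f_\mu$. Since $f_\mu(v)=0$, Taylor's formula gives the
  polynomial identity
  \begin{equation*}
    F_\mu(z+jv,j)=Q_\mu(z)+j\,\nabla f_\mu(v)\cdot z.
  \end{equation*}
  On setting $w=z+jv$, we get
  $a+jd=(w,F_1(w,j),\dots,F_m(w,j))$. For a fixed~$j$, this point depends
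  only on~$w$. Let us fix $v'\in\mathcal{V}$. When $0\le j\le k$, the
  first hypothesis shows that $w-jv'$ lies in $\prod_i[-Z_i,2Z_i)$. This
  leaves at most $3^rZ_1\cdots Z_r$ values of~$w$, as required.
\end{proof}

\section{Two case studies, and the proof of Theorem~\ref{Kakeya}}

Both parts of Theorem~\ref{Kakeya} are instances of the next lemma.

\begin{lem}
  \label{NoBundle}
  Assume~\eqref{conj} and let $C$ be a positive integer. When $k$ is
  large enough, there is no $(k,k^C,(\log k)^{1/C})$-bundle of dimension
  at most~$C$.
\end{lem}

\begin{proof}
  Suppose that such bundles exist for arbitrarily large~$k$.
  Lemma~\ref{Power} with $A=4C$ turns them into
  $(k,k^{8C^3},(\log k)^4)$-bundles of dimension~$1$. Let us fix an
  integer $E\ge\max(16C^3,1/\varepsilon_0)$ and set $N=k^E$. When $k$ is
  large, Theorem~\ref{Transfer} applies with $\varepsilon=1/E$. It gives
  $\rho^*(N)/\pi(N)\ge1+1/(5E\log E)$ for infinitely many~$N$, which
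  contradicts~\eqref{conj}.
\end{proof}

From now on in this section, we assume~\eqref{conj}. It is enough to
treat the case $\eta\le1$.

\subsection*{Progressions of every difference}
Let $k=\lceil D^\eta\rceil-1$. Suppose that $\Scal$ has fewer than
$D/(\log D)^\eta$ elements and contains $a_d+jd$ for $1\le d\le D$ and
$0\le j\le k$. Let $b_d\in[0,kD)$ be the remainder of $a_d$ modulo~$kD$.
Each integer $b_d+jd$ lies in $[0,2kD)$ and is congruent modulo~$kD$ to an
element of~$\Scal$, so these integers take at most $2|\Scal|$ values. The
pairs $(b_d,d)$ thus form a $(k,kD,\frac12(\log D)^\eta)$-bundle. When $D$
is large, we have $kD\le k^{3/\eta}$ and
$\frac12(\log D)^\eta\ge(\log k)^{\eta/3}$. This contradicts
Lemma~\ref{NoBundle} with $C=\lceil3/\eta\rceil$, and the first part of
the theorem is proved.

\subsection*{Sums of two cubes}
Let $n$ be large, $X=\lceil n^{1/3}\rceil$ and $k=\lfloor X/2\rfloor$. Let
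$\mathcal{V}$ be the set of points $(x,y,x^2,y^2)$, where $x$ and $y$ are
coprime positive integers with $x^3+y^3=n$. Suppose that
$|\mathcal{V}|>(\log n)^\eta$. We use Lemma~\ref{Quadrics} with
\begin{equation*}
  f_1=w_1^2-w_3,\qquad f_2=w_2^2-w_4,\qquad f_3=w_1w_3+w_2w_4-n,
\end{equation*}
and with $Z_1=Z_2=kX$ and $Z_3=Z_4=kX^2$. The first hypothesis holds
because $1\le x,y\le X$. The equations in the second one are equivalent to
\begin{equation*}
  z_3=2xz_1,\qquad z_4=2yz_2,\qquad x^2z_1+y^2z_2=0.
\end{equation*}
They imply that $y^2\mid z_1$ and $x^2\mid z_2$. But
\begin{equation*}
  \max(|z_1|,|z_2|)<X^2/2\le(n/2)^{2/3}\le\max(x,y)^2,
\end{equation*}
so one of $z_1,z_2$ vanishes, and then $z=0$. The coordinates
in~\eqref{defad} are at most $X^6\le k^7$ in absolute value. We have
obtained a $(k,k^7,(\log n)^\eta/81)$-bundle of dimension~$7$. This
contradicts Lemma~\ref{NoBundle} with $C=\lceil7/\eta\rceil$, and
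completes the proof of Theorem~\ref{Kakeya}.

\section{A special bundle}

We now apply Lemma~\ref{Quadrics} to a hyperbola. The close divisors that
we need come from the pigeonhole argument which is classical in the
Prouhet--Tarry--Escott problem, see~\cite[Section~21.9]{HW}.

\begin{lem}
  \label{Special}
  Let $n$ be a large enough integer and set
  $s=\lfloor\sqrt{n/(7\log n)}\rfloor$. For every integer
  $W\ge(2n)^{2n^2}$, there is a $(W^s,W^{7n},e^n/9)$-bundle of
  dimension~$1$.
\end{lem}

\begin{proof}
  Let $G=\prod_{1\le i\le2n}(W+i)$. To every subset $I$ of
  $\{1,\dots,2n\}$ with $n$ elements, we attach
  \begin{equation*}
    x_I=\prod_{i\in I}(W+i)=\sum_{0\le h\le n}e_h(I)W^{n-h},
    \qquad y_I=G/x_I.
  \end{equation*}
  Both $x_I$ and $y_I$ lie in $[W^n,2W^n]$. The elementary symmetric
  functions satisfy $1\le e_h(I)\le(2n^2)^h<W$. They are thus the digits
  of $x_I$ in base~$W$, so that $x_I$ determines~$I$.

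  The vector $(e_1(I),\dots,e_s(I))$ takes at most
  $(2n^2)^{s^2}\le e^{n/3}$ values. It is therefore constant on a family
  $\mathcal{I}$ of at least $\binom{2n}{n}e^{-n/3}\ge e^n$ subsets. When
  $I$ and $J$ belong to $\mathcal{I}$, we have
  \begin{equation}
    \label{closex}
    |x_I-x_J|\le\sum_{h>s}(2n^2)^hW^{n-h}
    \le2(2n^2)^{s+1}W^{n-s-1}\le\tfrac14W^{n-s-\frac12},
  \end{equation}
  since $8(2n^2)^{s+1}\le(2n)^{n^2}\le\sqrt W$. It follows that
  \begin{equation}
    \label{closey}
    |y_I-y_J|=\frac{y_I}{x_J}|x_I-x_J|\le\tfrac12W^{n-s-\frac12}.
  \end{equation}
  Furthermore, $\gcd(x_I,y_I)$ divides the product of the $n^2$ integers
  $\gcd(W+i,W+i')$ with $i\in I$ and $i'\in\{1,\dots,2n\}\setminus I$.
  Each of them is at most $2n$, so
  \begin{equation}
    \label{smallgcd}
    \gcd(x_I,y_I)\le(2n)^{n^2}\le\sqrt W.
  \end{equation}

  We use Lemma~\ref{Quadrics} with the single polynomial $w_1w_2-G$ and
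  \begin{equation*}
    \mathcal{V}=\{(x_I,y_I):I\in\mathcal{I}\},\qquad k=W^s,\qquad
    Z_1=Z_2=\lfloor W^{n-\frac12}\rfloor.
  \end{equation*}
  Its first hypothesis follows from~\eqref{closex} and~\eqref{closey}. As
  for the second one, the equation $y_Iz_1+x_Iz_2=0$ forces $z_1$ to be a
  multiple of $x_I/\gcd(x_I,y_I)$, and this integer is at least $Z_1$
  by~\eqref{smallgcd}. Hence $|z_1|<Z_1$ implies that $z_1=z_2=0$. The
  pairs~\eqref{defad} are
  \begin{equation*}
    a=(z_1,z_2,z_1z_2),\qquad d=(x_I,y_I,y_Iz_1+x_Iz_2),
  \end{equation*}
  and they form a $(W^s,W^{2n},e^n/9)$-bundle of dimension~$3$. As
  $(3W^{2n})^3\le W^{7n}$, Lemma~\ref{Power} with $A=1$ ends the proof.
\end{proof}

\section{Proof of Theorem~\ref{Dense} and of Corollary~\ref{Narrow}}

\begin{proof}[Proof of Theorem~\ref{Dense}]
  Let $N$ be a large integer. We select
  \begin{equation*}
    n=\lceil4\log\log N\rceil,\qquad W=\lfloor N^{1/(14n)}\rfloor.
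  \end{equation*}
  Then $\log W\asymp\log N/\log\log N$, so that $W\ge(2n)^{2n^2}$. The
  bundle given by Lemma~\ref{Special} has $H=W^{7n}\le\sqrt N$ and
  $R=e^n/9\ge(\log N)^3$. Its length is $k=W^s=N^\varepsilon$, where
  \begin{equation*}
    \varepsilon=\frac{s\log W}{\log N}\asymp\frac sn\asymp\frac1{\sqrt{n\log n}}.
  \end{equation*}
  Theorem~\ref{Transfer} applies, and
  $\varepsilon/\log(1/\varepsilon)\asymp n^{-1/2}(\log n)^{-3/2}$. This is
  the announced bound.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{Narrow}]
  Let $N=\lfloor(1-\frac12\delta(m))m\log m\rfloor$. We have
  $\delta(N)\sim\delta(m)$ and
  $\pi(N)=(1-\frac12\delta(m)+\Ocal(\log\log m/\log m))m$.
  Theorem~\ref{Dense} now gives
  $\rho^*(N)\ge(1+(\frac12+o(1))\delta(m))m$, which is at least~$m$ when
  $m$ is large.
\end{proof}

\end{document}
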